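\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\allowdisplaybreaks

\begin{document}

\title[A Hessian estimate and the classification of stable solutions]{A sharp Hessian estimate and the classification \\ of stable global solutions \\ of the Alt--Phillips problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp pointwise lower bound for the Hessian of global solutions of the free boundary problem
\[ \Delta u=\gamma u^{\gamma-1}\quad\text{in }\{u>0\}, \]
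in every dimension and for every $\gamma\in(-2,2)$. For the Bernoulli problem it reads $2u\,D^2u\ge-(1-|\nabla u|^2)\,\Id$. It implies that the free boundary is noncollapsed, and that its mean curvature controls all its principal curvatures.

For $\gamma\in(0,1)$, we deduce that stable global solutions are one dimensional whenever stable cones are flat. In particular, they are one dimensional in the plane, and also in $\R^3$ when $\gamma\le2/3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Alt--Phillips problem concerns the nonnegative critical points of the energy
\[ \int\frac{|\nabla u|^2}{2}+u^\gamma\chi_{\{u>0\}},\qquad\gamma\in(-2,2), \]
which satisfy
\begin{equation}\label{EQU}
\Delta u=\gamma u^{\gamma-1}\qquad\text{in }\{u>0\}.
\end{equation}
The regularity of the free boundary $\partial\{u>0\}$ is governed by solutions defined in the whole space. For minimizers it is enough to understand the homogeneous ones, called cones. For critical points that are only stable, one has to understand global solutions with no homogeneity.

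When $\gamma=0$ this is the Bernoulli problem of~\cite{AC}. Its minimizing cones are flat up to dimension six, see~\cite{JS,OAI}, but not in dimension seven, see~\cite{DJ}. Stable global solutions were shown to be one dimensional in $\R^3$ in~\cite{CFFS}, in $\R^4$ in~\cite{FS}, and up to $\R^6$, through a reduction to cones, in~\cite{LZ}.

When $\gamma\ne0$ much less is known. The theory was started in~\cite{AP} for positive exponents and in~\cite{DS} for negative ones. Planar cones were studied for all exponents by Dipierro, Karakhanyan and Valdinoci in~\cite{DKV}, where a resonance at $\gamma=-2$ was discovered. Fern\'andez-Real proved in~\cite{FR} that stable cones in $\R^3$ are flat if $\gamma\in(0,2/3]$, while Savin and Yu showed in~\cite{SY} that this fails for $\gamma$ close to $1$.

The goal of this paper is to go beyond cones. We first prove a convexity property shared by all global solutions, stable or not, and we then use it to classify the stable ones.

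Throughout, $n\ge2$. With the normalization of~\cite{DKV}, we set
\[ a:=\frac2{2-\gamma},\qquad s:=a\gamma\in(-1,+\infty),\qquad w:=\frac a{\sqrt2}\,u^{\frac1a},\qquad\Omega:=\{w>0\}. \]
Then~\eqref{EQU} becomes
\begin{equation}\label{EQ}
\Delta w=sh\quad\text{in }\Omega,\qquad\text{where}\quad h:=\frac{1-|\nabla w|^2}{2w}.
\end{equation}
A \emph{global solution} is a function $w:\R^n\to[0,+\infty)$ with Lipschitz constant at most~$1$ which is smooth in $\Omega$ and satisfies~\eqref{EQ}.\footnote{The bound $|\nabla w|\le1$ is Modica's inequality $|\nabla u|^2\le2u^\gamma$, see~\cite{Mo}. It holds for every Lipschitz classical solution in $\R^n$, by Lemma~\ref{MODICA}. For $\gamma\in(0,1)$ it also holds for every classical solution in $\R^n$ with nonempty free boundary, see~\cite[Proposition~4.1]{FR}.}

We call $w$ \emph{classical} near a point of $\partial\Omega$ if, near that point, $\Omega$ is one side of a smooth hypersurface, $w$ is smooth up to it, and $|\nabla w|=1$ on it. If no point is specified, this is required at all points of $\partial\Omega$. The principal curvatures $\kappa_1,\dots,\kappa_{n-1}$ of $\partial\Omega$ are taken positive when $\{w=0\}$ is convex, and $H$ denotes their sum.

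Our first result is the following:

\begin{theorem}\label{TH1}
Let $\gamma\in(-2,2)$ and let $w$ be a global solution. If $\gamma<0$, suppose additionally that $w$ is classical. Then,
\begin{equation}\label{MAIN}
-h\,\Id\le D^2w\le(n+s-1)\,h\,\Id\qquad\text{in }\Omega.
\end{equation}
Moreover, in each connected component of $\Omega$, either the first inequality is strict everywhere, or the component is a halfspace and $w$ is the distance from its boundary.
\end{theorem}

The lower bound cannot be improved by any constant factor, because at every classical free boundary point the second normal derivative of $w$ equals $-h$. For $\gamma\ge0$ nothing is assumed on $\partial\Omega$, so that singular solutions are included.

Integrating~\eqref{MAIN} we obtain a geometric statement:

\begin{theorem}\label{TH2}
In the setting of Theorem~\ref{TH1}, for all $x\in\Omega$ and $y\in\R^n$,
\begin{equation}\label{TWO}
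w(y)\ge w(x)+\nabla w(x)\cdot(y-x)-\frac{h(x)}2\,|y-x|^2.
\end{equation}
If $w$ is classical near $x_0\in\partial\Omega$, then $H(x_0)\ge0$ and $\Omega$ contains an open ball of radius $\frac{1+s}{H(x_0)}$ tangent to $\partial\Omega$ at $x_0$ (a halfspace if $H(x_0)=0$). Furthermore, at $x_0$,
\begin{equation}\label{CURV}
-\frac{H}{1+s}\le\kappa_i\le\frac{n+s-1}{1+s}\,H.
\end{equation}
\end{theorem}

This is an elliptic counterpart of the noncollapsing property of mean convex mean curvature flow, see~\cite{An}. To our knowledge, Theorems~\ref{TH1} and~\ref{TH2} are new even for the Bernoulli problem, where the inequality $H\ge0$ is well known and~\eqref{CURV} upgrades it to $\kappa_i\ge-H$. The closest earlier result is the pinching estimate of~\cite{FR}, which, in our notation, is the lower bound in~\eqref{MAIN} for cones in $\R^3$ with smooth cross section and positive exponent.

Let now $\gamma\in(0,1)$, that is $s\in(0,2)$. A global solution is \emph{stable} if\footnote{The form $Q$ is the second variation of the energy, computed in~\cite{KS}. Stability enters the proofs in~\cite{FR} through this inequality, see Proposition~2.4 there.}
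\begin{equation}\label{STAB}
Q(\varphi):=\int_\Omega w^s\Big(|\nabla\varphi|^2-\frac{sh}w\,\varphi^2\Big)\ge0
\end{equation}
for every compactly supported Lipschitz function $\varphi$ on $\R^n$.

The main obstacle to classifying stable solutions is the profile $|x_n|$. At large scales, it could hide two sheets of the free boundary joined by small necks. Theorem~\ref{TH1} allows us to exclude this in every dimension:

\begin{theorem}\label{TH3}
Let $\gamma\in(0,1)$. There exist $\delta$, $C>0$, depending only on $n$ and $\gamma$, with the following property. Let $w$ be a stable classical global solution such that $|w-V|\le\delta$ in $B_4$, where $V$ is either $|x_n|$ or $(x_n)_+$. Then,
\[ |\partial_nw|\ge\frac12\qquad\text{and}\qquad h+|D^2w|\le C\qquad\text{in }\Omega\cap B_{1/2}. \]
\end{theorem}

By a \emph{classical cone} we mean a nontrivial global solution which is positively homogeneous of degree one and classical away from the origin. It is \emph{flat} if it is a rotation of $(x_n)_+$.

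\begin{theorem}\label{TH4}
Let $\gamma\in(0,1)$. Assume that stable classical cones in $\R^j$ are flat whenever $3\le j\le n$. Then every nontrivial stable classical global solution in $\R^n$ is, up to a rigid motion,
\begin{equation}\label{ONED}
\text{either}\quad(x_n)_+\qquad\text{or}\quad(x_n)_++(-x_n-c)_+\quad\text{for some }c>0.
\end{equation}
\end{theorem}

The assumption is void for $n=2$. For $n=3$ and $\gamma\in(0,2/3]$, it is the content of~\cite[Theorem~1.1]{FR}. Hence:

\begin{corollary}\label{COR}
Let either $n=2$ and $\gamma\in(0,1)$, or $n=3$ and $\gamma\in(0,2/3]$. Then the only nontrivial stable classical global solutions are those in~\eqref{ONED}.
\end{corollary}

Some restriction on $\gamma$ is necessary in $\R^3$. Indeed, for $\gamma$ close to $1$ the radial cone is stable and lies below a smooth positive radial solution, see~\cite[Sections~3 and~4]{SY}, and the latter is then stable by formula~\eqref{HARDY} below. We do not obtain new classification results for cones in dimension three or higher, and the exact range of $n$ and $\gamma$ in which the assumption of Theorem~\ref{TH4} holds remains open.

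The paper is organized as follows. Section~\ref{S2} explains the ideas. Section~\ref{S3} contains the main computation, and Section~\ref{S4} a change of unknown needed for negative exponents. Theorems~\ref{TH1} and~\ref{TH2} are proved in Section~\ref{S5}. After the preparatory Sections~\ref{S6} and~\ref{S7}, Theorems~\ref{TH3} and~\ref{TH4} are proved in Section~\ref{S8}. Section~\ref{S9} relates our estimate to the resonance found in~\cite{DKV}.

\section{A heuristic discussion}\label{S2}

Nothing in this section is used in the proofs. The central object is the matrix
\[ B:=D^2w+h\,\Id. \]
It vanishes for the paraboloids $(R^2-|x|^2)/(2R)$, and~\eqref{TWO} says that at each point $w$ lies above the translate of such a paraboloid which has the same value and gradient.

To see why $B$ should have a sign, write $w=x_n+\e\phi$. To first order, $\dv(x_n^s\nabla\phi)=0$ and $h=-\e\,\partial_n\phi/x_n$. Seen from far away, a small neck at the origin acts as a point source, for which $\nabla\phi=-x\,|x|^{-n-s}$. In this case,
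\[ B=\e\,(n+s)\,|x|^{-n-s-2}\,x\otimes x. \]
This matrix is nonnegative and has rank one, so both inequalities in~\eqref{MAIN} are saturated. Modica's inequality forces the sources to be positive, which suggests that $B\ge0$ in general. The proof is a maximum principle for the least eigenvalue of $wB$, in the spirit of Hamilton's matrix Harnack estimate~\cite{Ha}. The equation for $B$ contains a large term of the wrong sign, and the key point is that rotating the eigenvector at the right speed cancels it exactly.

As for stability, \eqref{MAIN} gives $|D^2w|^2\le Ch^2$. Wherever $|\nabla w|$ is close to $1$, this is much smaller than the potential $sh/w$ in~\eqref{STAB}. Hence even some nonconvex functions of $\nabla w$ are subsolutions of the linearized equation in that region, and we can choose one that vanishes near both $e_n$ and $-e_n$. The remaining region consists of the necks, and each neck contributes a definite amount to the second variation. Testing stability with the tilt goes back to Schoen and Simon~\cite{SS} for minimal hypersurfaces, and the use of a De Giorgi iteration in that setting is due to Bellettini~\cite{Be}. A definite contribution of each neck to the tangential stability inequality also appears in~\cite{FS}.

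\section{An identity for the modified Hessian}\label{S3}

Let $v$ be a smooth positive function, and set
\[ p:=\nabla v,\qquad A:=D^2v,\qquad h:=\frac{1-|p|^2}{2v},\qquad B:=A+h\,\Id. \]
We assume that $\Delta v=\sigma(v)\,h$ for a smooth function $\sigma$. Equation~\eqref{EQ} is the case $v=w$ and $\sigma\equiv s$. Differentiating the definition of $h$ once and twice, we find
\begin{align}
v\,\nabla h&=-Bp,\label{DH}\\
v\,\partial_{ij}h&=-p_i\,\partial_jh-p_j\,\partial_ih-p\cdot\nabla A_{ij}-(BA)_{ij}.\label{DDH}
\end{align}
The trace of~\eqref{DDH} is
\begin{equation}\label{LAPH}
v\,\Delta h+(2+\sigma)\,p\cdot\nabla h=-|A|^2-\sigma h^2-\sigma'h\,|p|^2.
\end{equation}

\begin{lemma}\label{KEY}
Suppose that $B(x_0)$ is diagonal, with entries $b=b_1,b_2,\dots,b_n$, and let $p^\perp:=p-p_1e_1$. Let $X$ be a smooth unit vector field, depending only on $x_1$, such that $X=e_1$ and $\partial_1X=-p^\perp/v$ at $x_0$. Then $Z:=v\,BX\cdot X$ satisfies, at $x_0$,
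\begin{equation}\label{ID}
\Delta Z=\frac{\big((2-\sigma)p-4p^\perp\big)\cdot\nabla Z}{v}+\frac{\sigma b\,(|p|^2+2p_1^2)}{v}-|A|^2-\sigma(b-h)^2+E,
\end{equation}
where
\[ E:=-\sigma'h\,|p|^2+v\sigma''h\,p_1^2+v\sigma'h\,(b-h)-2\sigma'b\,p_1^2. \]
\end{lemma}

\begin{proof}
All quantities are evaluated at $x_0$. Set
\[ f:=BX\cdot X\qquad\text{and}\qquad S:=\frac1v\sum_j(b_j-b)\,p_j^2. \]
Since $Be_1$ is orthogonal to $\partial_1X$, we have $\nabla B_{11}=\nabla f=(\nabla Z-bp)/v$. Thus, by~\eqref{DH},
\begin{equation}\label{THIRD}
\partial_jA_{11}=\partial_jB_{11}-\partial_jh=\frac{(b_j-b)\,p_j+\partial_jZ}{v}.
\end{equation}
For $j>1$ we have $\partial_1B_{1j}=\partial_jA_{11}$. Also, $\partial_{11}X\cdot e_1=-|\partial_1X|^2$. Therefore
\begin{align*}
v\,\Delta f&=v\,\Delta B_{11}+4v\,(\partial_1B)e_1\cdot\partial_1X+2v\,(B-b\,\Id)\,\partial_1X\cdot\partial_1X\\
&=v\,\Delta B_{11}-2S-\frac{4\,p^\perp\cdot\nabla Z}v.
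\end{align*}
Now $\Delta B_{11}=\partial_{11}(\sigma h)+\Delta h$ and $A_{11}=b-h$. From~\eqref{DH}, \eqref{DDH}, \eqref{LAPH} and~\eqref{THIRD},
\begin{align*}
v\,\partial_{11}(\sigma h)&=\sigma\Big(\frac{2bp_1^2}v-S-\frac{p\cdot\nabla Z}v-b(b-h)\Big)-2\sigma'bp_1^2+v\sigma''hp_1^2+v\sigma'h(b-h),\\
v\,\Delta h&=(2+\sigma)\Big(S+\frac{b|p|^2}v\Big)-|A|^2-\sigma h^2-\sigma'h|p|^2.
\end{align*}
Finally,
\[ \Delta Z=v\,\Delta f+\frac{2\,p\cdot\nabla Z-2b|p|^2}v+\sigma hb. \]
When these formulas are added, the terms containing $S$ cancel and~\eqref{ID} follows.
\end{proof}

From now on $p$, $A$, $h$ and $B$ refer to $w$, unless a subscript says otherwise. Constants depend only on $n$ and $\gamma$, unless another dependence is indicated.

Near a classical free boundary point, $1-|p|^2$ vanishes on $\partial\Omega$, so $h$ is smooth up to the boundary. By~\eqref{DH} we have $Ap=-hp$ on $\partial\Omega$, and the other eigenvalues of $A$ are the $\kappa_i$. Taking the trace,
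\begin{equation}\label{HH}
H=(1+s)\,h\qquad\text{on }\partial\Omega.
\end{equation}

We can now justify the gradient bound in the definition of global solution.

\begin{lemma}\label{MODICA}
A classical solution of~\eqref{EQ} in $\R^n$ with $|\nabla w|\le L$ satisfies $|\nabla w|\le1$.
\end{lemma}

\begin{proof}
Let $N:=-h$ and
\begin{equation}\label{RHO}
\varrho(x):=\frac{R^2-|x|^2}{2R},\qquad\text{so that}\quad|\nabla\varrho|\le1\quad\text{and}\quad\varrho\,|\Delta\varrho|\le n\quad\text{in }B_R.
\end{equation}
Suppose that $\varrho N$ has a positive maximum $M$ on $\overline\Omega\cap\overline{B_R}$. At an interior maximum point, $|\nabla N|\le N/\varrho$ and $\Delta N\le CN/\varrho^2$. At a maximum point on $\partial\Omega$, we have $w=0$ and $p\cdot\nabla N\le N/\varrho$. In both cases $|p|\ge1$ and $w/\varrho=wN/M\le L^2/M$.

By~\eqref{DH}, $Ap=Np+w\nabla N$, whence $|A|\ge N(1-w/\varrho)$. If $M$ is large, \eqref{LAPH} thus gives
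\[ \frac{1+s}2\,N^2\le|A|^2+sN^2=w\,\Delta N+(2+s)\,p\cdot\nabla N\le\frac{C_LN}\varrho. \]
Hence $M$ is bounded independently of $R$. Letting $R\to+\infty$ we get $N\le0$.
\end{proof}

\section{A special function for negative exponents}\label{S4}

When $s<0$, the second term on the right of~\eqref{ID} has the wrong sign at a negative minimum. We therefore deform $w$ through a family of functions, in such a way that~\eqref{ID} is needed only when $b=0$.

Let $\beta:=-s\in(0,1)$. For $\e>0$, define
\[ G(t):=\int_0^t\frac{dr}{\sqrt{1+\e r^\beta}},\qquad v:=G(w),\qquad Y:=\e w^\beta,\qquad\theta:=\frac Y{1+Y}. \]
Evaluating $G$ and its derivatives at $w$, we have $(G')^2=1-\theta$, $wG''=-\frac\beta2\theta G'$ and $wG'\le G\le w$. We also set
\[ m(Y):=\frac{GG'}w=\frac1{\sqrt{1+Y}}\int_0^1\frac{dr}{\sqrt{1+Yr^\beta}}, \]
which is a smooth function of $Y\in[0,+\infty)$.

\begin{lemma}\label{DEFORM}
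Let $w$ be a global solution. Then, in $\Omega$, we have $h_v\ge\theta/(2w)$ and
\begin{equation}\label{TT}
T(x,\e):=vB_v=m(Y)\Big(wA-\frac{\beta\theta}2\,p\otimes p\Big)+\frac{1-|p|^2+\theta|p|^2}2\,\Id.
\end{equation}
Moreover, $\Delta v=\sigma(v)\,h_v$ for a function $\sigma$ such that
\begin{equation}\label{SIGMA}
-\beta\le\sigma\le0,\qquad\sigma'\ge0,\qquad v\sigma''\le\sigma'.
\end{equation}
\end{lemma}

\begin{proof}
The first two claims follow from the chain rule and from $1-|\nabla v|^2=1-|p|^2+\theta|p|^2\ge\theta$. Next,
\[ \Delta v=sG'h+G''|p|^2=-\frac{\beta G'}{2w}\,(1-|\nabla v|^2), \]
so that $\sigma=-\beta m\in[-\beta,0]$. Setting $z:=1-wG'/G\in[0,1)$, we compute
\[ \frac{\sigma'(v)}v=\frac\beta{w^2}\Big(z+\frac{\beta\theta}2\Big)\ge0. \]
Since $w\,\partial_wz=(1-z)\big(\frac{\beta\theta}2-z\big)\le\frac{\beta\theta}2$ and $w\,\partial_w\theta=\beta\theta(1-\theta)\le\theta$, we have
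\[ w\,\partial_w\Big(z+\frac{\beta\theta}2\Big)\le\beta\theta\le2\Big(z+\frac{\beta\theta}2\Big). \]
Thus $\sigma'(v)/v$ is nonincreasing, which is the last inequality in~\eqref{SIGMA}.
\end{proof}

\section{Proof of Theorems~\ref{TH1} and~\ref{TH2}}\label{S5}

Global solutions are preserved by the rescalings $w(x_0+rx)/r$. If $w(x_0)=1$, then $w\ge1/2$ in $B_{1/2}(x_0)$. Interior elliptic estimates and scaling thus give
\begin{equation}\label{INT}
|D^jw|\le C_j\,w^{1-j}\qquad\text{in }\Omega.
\end{equation}
Consequently, any sequence of global solutions which is bounded at one point has a subsequence converging locally uniformly to a global solution, and the convergence is smooth where the limit is positive.

\begin{proof}[Proof of Theorem~\ref{TH1}]
We first show that $B\ge0$.

\smallskip\noindent\emph{The case $s\ge0$.} The least eigenvalue $\zeta$ of $wB$ is scale invariant, and it is bounded by~\eqref{INT}. Suppose that $\inf\zeta<0$. We rescale by $w(x_i)$ around the points $x_i$ of a minimizing sequence and pass to the limit. This gives a global solution for which $\zeta$ attains a negative minimum at a point of $\Omega$.

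At this point we use Lemma~\ref{KEY}, with $b<0$ the least eigenvalue of $B$. Since $Z\ge\zeta$, the function $Z$ has a minimum there too. As $E=0$ and $h\ge0$, formula~\eqref{ID} yields
\[ 0\le\Delta Z\le-|A|^2\le-(b-h)^2<0, \]
a contradiction.

\smallskip\noindent\emph{The case $s<0$.} Let $\varrho$ be as in~\eqref{RHO}. For $K>0$ and $x\in\Omega\cap B_R$, let $\zeta_K(x)$ be the least eigenvalue of $T(x,K\varrho(x)^{-\beta})$. Here $Y=K(w/\varrho)^\beta$, and by~\eqref{TT}
\[ \zeta_K\ge\frac{(1-\beta)\,Y}{2(1+Y)}-\frac{w|A|}{\sqrt{1+Y}}. \]
In view of~\eqref{INT}, there is a constant $Y_0$ such that $\zeta_K>0$ wherever $Y\ge Y_0$. Since $w$ is classical, $A$ is bounded in $\Omega\cap B_R$. As $Y\ge K(w/R)^\beta$, it follows that, for some $c_R>0$ depending also on $w$ and $R$,
\[ \{\zeta_K\le0\}\subseteq\big\{w^{1-\beta}\ge c_RK\big\}\cap\big\{Kw^\beta\le Y_0\,\varrho^\beta\big\}. \]
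The sets on the right are compact in $\Omega\cap B_R$, decrease as $K$ grows, and are empty for large~$K$.

Suppose that $\zeta_K\le0$ somewhere, for some $K\ge Y_0$. Then there is a largest such $K$, and for this value $\zeta_K\ge0$ in $\Omega\cap B_R$, with equality at a point $x_0$. At $x_0$ we have $Y\le Y_0$, hence $w\le\varrho$. We claim that
\begin{equation}\label{KBOUND}
K\le C.
\end{equation}
Let $\e_0:=K\varrho(x_0)^{-\beta}$ and let $v$ be the corresponding function from Section~\ref{S4}. Take $X$ and $Z$ as in Lemma~\ref{KEY} for this $v$, with $b=0$, and note that $|\nabla X|\le|\nabla v|/v\le1/w$ at $x_0$. Define
\[ \Psi(x,\tau):=T(x,\e_0e^\tau)X\cdot X\qquad\text{and}\qquad\tau(x):=-\beta\log\frac{\varrho(x)}{\varrho(x_0)}. \]
Then $Z=\Psi(\cdot,0)$, and $\Psi(x,\tau(x))$ has a minimum at $x_0$. In~\eqref{TT}, the derivative $\partial_\tau$ acts as $Y\partial_Y$ on smooth functions of $Y$. Hence, by~\eqref{INT},
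\[ |\partial_\tau\Psi|+|\partial^2_\tau\Psi|+w\,|\nabla_x\partial_\tau\Psi|\le CY\qquad\text{at }(x_0,0). \]
Since $|\nabla\tau|\le1/\varrho$, $|\Delta\tau|\le C/\varrho^2$ and $w\le\varrho$, the conditions for a minimum give
\[ |\nabla Z|\le\frac{CY}\varrho\qquad\text{and}\qquad\Delta Z\ge-\frac{CY}{w\varrho}\qquad\text{at }x_0. \]
On the other hand, $b=0$ and~\eqref{SIGMA} imply $E\le0$, and $-h_v$ is an eigenvalue of $A_v$. Thus~\eqref{ID} gives
\[ \Delta Z\le\frac{C\,|\nabla Z|}w-(1-\beta)\,h_v^2\le\frac{CY}{w\varrho}-\frac{Y^2}{Cw^2}. \]
We conclude that $Y\le Cw/\varrho\le C(w/\varrho)^\beta$, which is~\eqref{KBOUND}.

Accordingly, $\zeta_K>0$ in $\Omega\cap B_R$ for a value of $K$ independent of $R$. As $R\to+\infty$ with $x$ fixed, we have $Y\to0$ and $T\to wB$. Hence $B\ge0$.

\smallskip\noindent\emph{Conclusion.} The trace of $B$ is $(n+s)h$, so $0\le B\le(n+s)h\,\Id$, which is~\eqref{MAIN}. If $B$ has a null eigenvalue at $x_0\in\Omega$, then~\eqref{ID} gives $0\le-|A|^2-sh^2\le-(1+s)h^2$ there, so that $h(x_0)=0$. By~\eqref{DH} we have $w|\nabla h|\le(n+s)h$, hence $h$ vanishes in the whole component of $x_0$. In this component $A=0$ and $|p|=1$, which proves the last claim.
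\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH2}]
Fix $y$ and let $\ell(x)$ be the right hand side of~\eqref{TWO}. Set
\[ d(x):=\frac{|y-x|^2}{w(x)}\qquad\text{and}\qquad\xi(x):=y-x+\frac{d(x)}2\,p(x). \]
From~\eqref{DH} and the definition of $h$, we compute
\[ \nabla\ell=B\xi,\qquad\nabla d=-\frac{2\xi}w,\qquad|\xi|^2=d\,\Big(\ell+\frac d4\Big),\qquad p\cdot\xi=\ell-w+\frac{d\,(1+|p|^2)}4. \]
We may assume that $\ell_0:=\ell(x)>0$. Along the integral curve of $\xi$ starting at $x$,
\[ \dot\ell=B\xi\cdot\xi\ge0,\qquad\dot w\ge\ell_0-w,\qquad\dot d\le-\frac{2\ell_0}w\,d. \]
Thus $w$ stays bounded away from zero. Also, $d$ stays bounded, and so does the curve, because $w$ grows at most linearly. The curve therefore exists for all times, and $d\to0$ along it. Hence it converges to $y$, the point $y$ lies in $\Omega$, and $\ell_0\le\ell(y)=w(y)$. This proves~\eqref{TWO}.

If $w$ is classical near $x_0\in\partial\Omega$, we let $x\to x_0$ in~\eqref{TWO}. The right hand side is then positive exactly in a ball of radius $1/h(x_0)$ tangent to $\partial\Omega$ at $x_0$. The remaining claims follow from~\eqref{HH} and~\eqref{MAIN}.
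\end{proof}

\section{Some tools for positive exponents}\label{S6}

In Sections~\ref{S6}, \ref{S7} and~\ref{S8} we assume $\gamma\in(0,1)$ and set $k:=s/2=a-1\in(0,1)$. Integrals involving $w$ are taken over $\Omega$. The linearized operator is
\[ L\varphi:=w^{-s}\dv(w^s\nabla\varphi)+\frac{sh}w\,\varphi. \]
Direct computations from~\eqref{EQ} give $Lp_j=0$ and, for every constant $c$,
\begin{equation}\label{LLL}
L\frac{1+|p|^2}2=|A|^2+sh^2,\qquad L(c-p_n^2)=(c+p_n^2)\,\frac{sh}w-2|\nabla p_n|^2.
\end{equation}
Similarly $Lw^{-k}=k(1-k)w^{-k-2}$, and therefore
\begin{equation}\label{HARDY}
Q(w^{-k}\eta)=\int|\nabla\eta|^2-k(1-k)\int\frac{\eta^2}{w^2}\qquad\text{for all }\eta\in C^\infty_c(\Omega).
\end{equation}

We call a global solution \emph{weakly stable} if~\eqref{STAB} holds for test functions with compact support in $\Omega$. Both notions of stability pass to locally uniform limits, by Fatou's Lemma. If a solution is independent of some variables, both notions also pass to its restriction to the other variables, as one sees by using wide cutoffs in the former.

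The next lemma collects the usual nondegeneracy property and the monotonicity formula of Weiss~\cite{We}. We check that they require no regularity of $\partial\Omega$.

\begin{lemma}\label{WEISS}
Let $w$ be a global solution. Then,
\begin{equation}\label{NONDEG}
\sup_{B_r(x)}w^2\ge\frac{kr^2}n\qquad\text{for all }x\in\overline\Omega\text{ and }r>0,
\end{equation}
and, for every $R>0$,
\begin{equation}\label{LAYER}
\lim_{\e\searrow0}\frac1\e\int_{B_R\cap\{w<\e\}}w^s=0.
\end{equation}
Moreover, for every $x_0$, the function
\[ W(r):=\frac1{r^{n+s}}\int_{B_r(x_0)}w^s(1+|p|^2)-\frac1{a\,r^{n+s+1}}\int_{\partial B_r(x_0)}w^{s+2} \]
is nondecreasing, and it is constant only if $w$ is homogeneous of degree one about $x_0$.
\end{lemma}

\begin{proof}
In $\Omega$ we have $\Delta w^2=2|p|^2+2k(1-|p|^2)\ge2k$. So~\eqref{NONDEG} follows from the maximum principle for $w^2-k|\cdot-x|^2/n$ in $\Omega\cap B_r(x)$.

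Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1/2]$ and $\chi=1$ on $[1,+\infty)$. We test the identity $\dv(w^kp)=kw^{k-1}$ with $\eta\,\chi(w/\e)$, where $\eta\ge0$ is a cutoff. The term containing $\chi'$ has a favorable sign, so $w^{k-1}$ is integrable in $\Omega\cap B_R$. Since $w^s/\e\le\e^kw^{k-1}$ where $w<\e$, we obtain~\eqref{LAYER}.

In $\Omega$ we also have
\[ \dv\big(w^s(1+|p|^2)\,\Id-2w^s\,p\otimes p\big)=0\qquad\text{and}\qquad\dv(w^{s+1}p)=w^s(k+a|p|^2). \]
Multiplying test functions by $\chi(w/\e)$ and using~\eqref{LAYER}, we see that these identities hold in $\R^n$ in the sense of distributions. Taking $x_0=0$, we test them in $B_r$ with $x$ and $1$, respectively. This gives, for almost every $r$,
\[ W'(r)=\frac2{r^{n+s+2}}\int_{\partial B_r}w^s\,(x\cdot p-w)^2.\qedhere \]
\end{proof}

The quantity $W$ is continuous under locally uniform convergence of global solutions. Hence blow-ups at points of $\partial\Omega$, and blow-downs of nontrivial solutions, are homogeneous of degree one. They are nontrivial by~\eqref{NONDEG}. For a homogeneous solution, the last divergence identity gives $W=\frac1a\int_{B_1}w^s$. In particular, if $W_0>0$ is the value of $W$ for $(x_n)_+$, then its value for $|x_n|$ is $2W_0$.

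Let now $w$ be classical. Suppose that $F$ is locally Lipschitz in $\overline\Omega$ and $LF\ge P$ weakly in $\Omega$, where $wP$ is bounded on bounded sets. We test this inequality with $F_+\eta^2\chi(w/\e)$ and let $\e\searrow0$. By~\eqref{LAYER} and the integrability of $w^{s-1}$,
\begin{equation}\label{CACC}
Q(F_+\eta)+\int w^sP\,F_+\,\eta^2\le\int w^sF_+^2\,|\nabla\eta|^2
\end{equation}
for every compactly supported Lipschitz function $\eta$. If $w$ is also stable, the first identity in~\eqref{LLL} then yields
\begin{equation}\label{HSQ}
\int_{B_r(x)}w^sh^2\le Cr^{n+s-2}\qquad\text{whenever }w(x)\le r.
\end{equation}

\begin{lemma}\label{EPSREG}
There exists $\e_0\in(0,1/2]$ such that, if $w$ is a classical global solution with $|p|^2\ge1-\e_0$ in $\Omega\cap B_1$, then $h\le4$ in $\Omega\cap B_{1/2}$.
\end{lemma}

\begin{proof}
Otherwise, the maximum of $(1-|x|)h$ on $\overline\Omega\cap\overline{B_1}$ is at least $2$. Rescaling by $1/h$ around a maximum point, we reduce to the case
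\[ h(0)=1,\qquad h\le2\quad\text{and}\quad2wh\le\e_0\quad\text{in }\overline\Omega\cap\overline{B_1}. \]
Let $\mathcal M:=w\Delta+(2+s)\,p\cdot\nabla$. In this set, \eqref{LAPH} and Theorem~\ref{TH1} give $\mathcal Mh\ge-C$. Also $\mathcal Mw\ge1$, and $\mathcal M|x|^2\le C$ where $w\le1$. We fix $\Lambda\ge1$ so large that
\[ \Theta:=h+\Lambda w-3|x|^2 \]
satisfies $\mathcal M\Theta>0$ where $w\le1$. Let $\omega:=1/(4\Lambda)$ and $\e_0:=\omega/2$.

Consider the maximum of $\Theta$ on $\overline\Omega\cap\overline{B_1}\cap\{w\le\omega\}$. This set contains the origin, so the maximum is at least $1$. It is not attained where $|x|=1$ or $w=\omega$, since $\Theta\le1/2$ there. At an interior maximum point we would have $\mathcal M\Theta\le0$. The same holds at a maximum point on $\partial\Omega$, where $\mathcal M\Theta$ is $2+s$ times the inner normal derivative of $\Theta$. This is a contradiction.
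\end{proof}

\section{Planar solutions and the contribution of a neck}\label{S7}

\begin{lemma}\label{PLANE}
Let $w$ be a nontrivial, weakly stable global solution in $\R^2$.
\begin{itemize}
\item[(i)] If $w$ is homogeneous of degree one, then it is a rotation of $(x_2)_+$ or of $|x_2|$.
\item[(ii)] If $\Omega$ is connected and $\partial_1w\ge0$, then $w=(x_2)_+$ up to a rigid motion.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Write $w=r\,y(\vartheta)$ in polar coordinates. If $y$ never vanished, then $w\le|x|$ and~\eqref{HARDY} would give a Hardy inequality in $\R^2\setminus\{0\}$, which is false. Hence each component of $\{y>0\}$ is an arc with $y=0$ at its ends. On such an arc,
\[ y\,(y''+y)=k\,\big(1-y^2-(y')^2\big). \]
As in~\cite{DKV}, it follows that $y^s(1-y^2-(y')^2)$ is constant. The constant is zero, because $s>0$ and $y'$ is bounded. So $y''+y=0$ and $y^2+(y')^2=1$. The arc is thus a half circle on which $y$ is a translate of the sine, and (i) follows.

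(ii) By (i), the limit of $W$ at infinity is $W_0$ or $2W_0$. It does not depend on the center, since the blow-downs do not.

In the first case, a blow-down vanishes in a halfplane, so $\partial\Omega\ne\varnothing$ by~\eqref{NONDEG}. At a point of $\partial\Omega$ we have $W(0^+)\ge W_0$, again by (i). Thus $W\equiv W_0$, and the claim follows from Lemma~\ref{WEISS} and (i).

In the second case, the monotonicity in $x_1$ forces every blow-down to be $|x_2|$, that is
\[ w_R(x):=\frac{w(Rx)}R\to|x_2|\qquad\text{as }R\to+\infty. \]
The sets $\Gamma_\tau:=\{x_2:w(\tau,x_2)=0\}$ are then compact, and they decrease as $\tau$ grows. Suppose that one of them is empty. Then $w_R>0$ in $\{x_1>1\}$ for large $R$. By~\eqref{HARDY} and Fatou's Lemma, $\eta^2/x_2^2$ would be integrable for every $\eta\in C^\infty_c(\{x_1>1\})$, which is false. Hence the sets $\Gamma_\tau$ have a common point, and $w$ vanishes on a horizontal line. This line disconnects $\Omega$, so the second case does not occur.
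\end{proof}

In $\R^n$, we set
\[ p':=(p_1,\dots,p_{n-1})\qquad\text{and}\qquad g:=|p'|. \]
Since $Lp_j=0$, we have $Lg\ge0$ weakly in $\Omega$. Moreover, by the computation of Sternberg and Zumbrun~\cite{SZ},
\begin{equation}\label{SZ}
Lg=g\,\big|\nabla(p'/g)\big|^2\qquad\text{where }g>0.
\end{equation}
The next result says that $g$ is quantitatively far from being a solution around any point at which $|p|$ is not close to $1$.

\begin{lemma}\label{GAIN}
For every $t_0>0$ there exists $K\ge1$ with the following property. If $w$ is a weakly stable global solution with $w(0)=1$ and $h(0)\ge t_0$, then there is $\varphi\in C^\infty_c(B_K\cap\{w>1/K\})$ such that
\[ \|\varphi\|_{C^2}\le K\qquad\text{and}\qquad\int w^sg\,L\varphi>1. \]
\end{lemma}

\begin{proof}
These solutions form a compact set for locally uniform convergence. If $\varphi$ and $K$ work for one of them, they also work for all nearby ones. As $\varphi$ can be multiplied by any real number, it suffices to show that none of these solutions satisfies $Lg=0$ in $\Omega$ in the sense of distributions.

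Suppose that $Lg=0$, and let $U$ be the component of $\Omega$ containing the origin. By the strong maximum principle, either $g\equiv0$ or $g>0$ in $U$. In the second case $p'/g$ is constant in $U$, by~\eqref{SZ}. In both cases, after a rotation of the first $n-1$ variables, $p'=g\,e_1$ in $U$.

The function $w\chi_U$ is a weakly stable global solution, whose gradient is $p\chi_U$ almost everywhere. It therefore depends only on $(x_1,x_n)$, it is nondecreasing in $x_1$, and its positivity set is connected. Lemma~\ref{PLANE}(ii) gives $h(0)=0$, a contradiction.
\end{proof}

\section{Proof of Theorems~\ref{TH3} and~\ref{TH4}}\label{S8}

\begin{proof}[Proof of Theorem~\ref{TH3}]
We take $\delta\le1$, so that $w\le5$ in $B_4$.

\smallskip\noindent\emph{Step 1: the test function.} By Theorem~\ref{TH1}, there is $C_1$ such that $2|A|^2\le C_1h^2$. We set
\[ t_0:=\min\Big\{\frac s{4C_1},\,\e_0\Big\}\qquad\text{and}\qquad\mathcal N:=\{x\in\Omega:wh\ge t_0\}, \]
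with $\e_0$ as in Lemma~\ref{EPSREG}. Let $c\in[1-t_0,1]$. By~\eqref{LLL},
\begin{equation}\label{NONCONV}
L(c-p_n^2)\ge\frac{sh}{2w}-C_1h^2\ge\frac{sh}{4w}-C_1h^2\chi_{\mathcal N}.
\end{equation}
For $\mu\in(0,1)$ to be chosen, define in $\Omega$
\[ f:=\big(g+\mu\,(c-p_n^2)\big)_+. \]
Then $f\le2$, $|f-g|\le\mu$ and $|\nabla f|\le Ch$. In $\mathcal N$ we have $p_n^2\le1-2t_0$, hence $f\ge\mu t_0$.

Let $\eta$ be a function supported in $B_3$, with $0\le\eta\le1$ and Lipschitz constant at most $M$, where $M\ge1$. Write
\[ J:=M^2\int_{\{\eta>0\}}w^sf^2. \]
Since $Lg\ge0$, we deduce from~\eqref{CACC} and~\eqref{NONCONV} that
\begin{equation}\label{STEP1}
Q(f\eta)+\frac{\mu s}4\int w^{s-1}hf\eta^2\le J+2C_1\mu\int_{\mathcal N}w^sh^2\eta^2.
\end{equation}

\smallskip\noindent\emph{Step 2: the necks.} We claim that, if $\mu$ is small,
\begin{equation}\label{STEP2}
\int_{\mathcal N}w^sh^2\eta^2\le C_2\,Q(f\eta)+C\mu^{-2}J,
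\end{equation}
with constants independent of $\mu$.

Let $K$ be given by Lemma~\ref{GAIN}. For $x\in\mathcal N$ and $r:=w(x)$, the lemma and a rescaling provide $\varphi\in C_c^\infty(\Omega\cap B_{Kr}(x))$ with
\begin{equation}\label{BUMP}
\int w^sg\,L\varphi\ge r^{n+s-2}\qquad\text{and}\qquad\int w^s|L\varphi|+Q(\varphi)\le C_3\,r^{n+s-2},
\end{equation}
for a constant $C_3\ge1$. We set $\Lambda:=8KC_3$ and assume $\mu\le1/(4C_3)$.

In $\mathcal N\cap\{\eta\le\Lambda Mw\}$ we have $h\eta\le\Lambda M\le\Lambda Mf/(\mu t_0)$. So this set contributes at most $C\mu^{-2}J$ to~\eqref{STEP2}.

By Vitali's covering lemma, there are points $x_i$ in $\mathcal N':=\mathcal N\cap\{\eta>\Lambda Mw\}$ such that, with $r_i:=w(x_i)$, the balls $B_{Kr_i}(x_i)$ are disjoint and the balls $B_{5Kr_i}(x_i)$ cover $\mathcal N'$. They are finitely many, because $h$ is bounded in $\Omega\cap B_3$, so that the $r_i$ are bounded away from zero. Set $\eta_i:=\eta(x_i)>\Lambda Mr_i$. Then $\eta\le2\eta_i$ in $B_{5Kr_i}(x_i)$, and~\eqref{HSQ} gives
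\[ \int_{\mathcal N'}w^sh^2\eta^2\le C\,\Sigma,\qquad\text{where}\quad\Sigma:=\sum_i\eta_i^2\,r_i^{n+s-2}. \]
Let $\varphi_i$ be as in~\eqref{BUMP} for the point $x_i$. In $\Omega\cap B_{Kr_i}(x_i)$,
\[ |f\eta-g\eta_i|\le2KMr_i+\mu\eta_i\le\frac{\eta_i}{2C_3},\qquad\text{whence}\qquad\int w^sf\eta\,L\varphi_i\ge\frac{\eta_i\,r_i^{n+s-2}}2. \]
The functions $\varphi_i$ have disjoint supports. By stability,
\[ 0\le Q\Big(f\eta+\frac1{2C_3}\sum_i\eta_i\varphi_i\Big)\le Q(f\eta)-\frac\Sigma{2C_3}+\frac\Sigma{4C_3}. \]
Thus $\Sigma\le4C_3\,Q(f\eta)$, and~\eqref{STEP2} is proved.

\smallskip\noindent\emph{Step 3: an improved weight.} We now fix $\mu$ so small that also $2C_1C_2\mu\le1$. Since $Q(f\eta)\ge0$, inequalities~\eqref{STEP1} and~\eqref{STEP2} give
\[ \int w^{s-1}hf\eta^2\le CJ. \]
Moreover, $\dv(w^sp)=kw^{s-1}(1+|p|^2)\ge kw^{s-1}$, and $w^sp$ vanishes on $\partial\Omega$. Integrating by parts, and recalling that $|\nabla f|\le Ch$ and $w\le5$, we obtain
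\begin{equation}\label{STEP3}
k\int w^{s-1}f^2\eta^2\le\int w^s\,|\nabla(f^2\eta^2)|\le C\int w^shf\eta^2+2J\le CJ.
\end{equation}

\smallskip\noindent\emph{Step 4: iteration.} For $j\ge0$, let $f_j$ be the function $f$ corresponding to $c=1-t_0+2^{-j-1}t_0$. Set
\[ R_j:=1+2^{-j}\qquad\text{and}\qquad I_j:=\int_{B_{R_j}}w^sf_j^2. \]
Suppose that $x\in\Omega\cap B_{R_{j+1}}$ and $f_{j+1}(x)>0$. Then $f_j(x)\ge2^{-j-2}\mu t_0$. Since $|\nabla f_j|\le C/w$, there is a small constant $c_0>0$ such that $f_j\ge c_02^{-j}$ and $w\ge w(x)/2$ in the ball of center $x$ and radius $c_02^{-j}w(x)$, and this ball lies in $B_{R_j}$. Therefore
\[ w(x)^{n+s}\le C\,2^{(n+2)j}I_j. \]
We combine this bound with~\eqref{STEP3}, applied to $f_j$ and to a cutoff between $B_{R_{j+1}}$ and $B_{R_j}$. As $f_{j+1}\le f_j$, we find
\[ I_{j+1}\le\big(C\,2^{(n+2)j}I_j\big)^{\frac1{n+s}}\int_{B_{R_{j+1}}}w^{s-1}f_j^2\le C^{j+1}\,I_j^{1+\frac1{n+s}}. \]
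Hence $I_j\to0$, provided that $I_0$ is smaller than a suitable constant.

This is the case when $\delta$ is small. Indeed, as $\delta\to0$, the gradient $p$ approaches $\pm e_n$ uniformly on compact subsets of $B_4\cap\{V>0\}$, by~\eqref{INT}. So $f_0$ vanishes on any given such subset, while $w^s$ is small where $V$ is small.

We conclude that $g+\mu(1-t_0-p_n^2)\le0$ in $\Omega\cap B_1$. In particular, $p_n^2\ge1-\e_0\ge1/2$ there. Lemma~\ref{EPSREG} and Theorem~\ref{TH1} complete the proof.
\end{proof}

In the last proof we use the following result, see~\cite[Proposition~2.2]{CT}. If $\partial\Omega$ is of class $C^{1,\alpha}$ near a point, $w$ is a solution of~\eqref{EQ} of class $C^{1,\alpha}$ up to $\partial\Omega$, and $|\nabla w|=1$ on $\partial\Omega$, then $w$ is classical near that point.

\begin{proof}[Proof of Theorem~\ref{TH4}]
Let $\mathcal K$ be the closure, under locally uniform convergence, of the set of stable classical global solutions in $\R^n$. Its elements are stable global solutions, and it is invariant under rigid motions and rescalings. We claim that
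\begin{equation}\label{CLAIM}
\text{each nontrivial homogeneous element of $\mathcal K$ is a rotation of $(x_n)_+$ or of $|x_n|$.}
\end{equation}
This implies the theorem. Indeed, by~\eqref{CLAIM}, Theorem~\ref{TH3} applies, up to a rotation, to $w(R_ix)/R_i$ for a sequence $R_i\to+\infty$. Thus $h\le C/R_i$ in $\Omega\cap B_{R_i/2}$, and so $h\equiv0$. By Theorem~\ref{TH1}, each component of $\Omega$ is a halfspace in which $w$ is the distance from the boundary. Since $w$ is classical, this gives~\eqref{ONED}.

To prove~\eqref{CLAIM}, we use Federer's dimension reduction. Suppose that it fails, and choose a counterexample $w$ depending on the least possible number $j$ of variables. Lemma~\ref{PLANE}(i) gives $j\ge3$. Let $x_0\in\partial\Omega$ be a nonzero point of $\R^j\times\{0\}$. We will show that $w$ is classical near $x_0$. Then the restriction of $w$ to $\R^j$ is a stable classical cone which is not flat, against our assumption.

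A blow-up of $w$ at $x_0$ is a nontrivial homogeneous element of $\mathcal K$. It is invariant also in the direction of $x_0$, so it depends on at most $j-1$ variables. By the choice of $j$, after a rigid motion taking $x_0$ to the origin, this blow-up is $V=(x_n)_+$ or $V=|x_n|$. After a rescaling, $w$ is as close to $V$ in $B_4$ as we wish. Applying Theorem~\ref{TH3} to classical solutions that converge to $w$, we get
\begin{equation}\label{BOUNDS}
|\partial_nw|\ge\frac12\qquad\text{and}\qquad h+|D^2w|\le C\qquad\text{in }\Omega\cap B_{1/2}.
\end{equation}

We work in the cylinder $\{|x'|<1/4,\ |x_n|<1/4\}$, where $x=(x',x_n)$. By~\eqref{BOUNDS}, the restriction of $w$ to a vertical segment has no positive local maximum or minimum. If $V=|x_n|$, its zero set is therefore a nonempty interval $[\psi_-(x'),\psi_+(x')]$, close to $0$. If $V=(x_n)_+$, then $w=0$ for $x_n\le-1/8$, by~\eqref{NONDEG}, and the zero set has the form $\{x_n\le\psi_+(x')\}$.

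For small $\e>0$, the set $\{w=\e,\ x_n>\psi_+\}$ is a graph, with $C^2$ norm bounded independently of $\e$ thanks to~\eqref{BOUNDS}. Letting $\e\searrow0$, we see that $\psi_+\in C^{1,1}$. Again by~\eqref{BOUNDS}, $w$ is $C^{1,1}$ in $\{x_n\ge\psi_+\}$, and $|p|^2=1-2wh$ equals $1$ on the graph of $\psi_+$. By~\cite{CT}, the function $w\chi_{\{x_n>\psi_+\}}$ is classical near the origin. If $V=(x_n)_+$, this is the desired conclusion.

It remains to exclude $V=|x_n|$. In this case, the same argument applies below the graph of $\psi_-$. Since $V$ is a blow-up of $w$, the two graphs pass through the origin and are tangent to $\{x_n=0\}$ there. Their mean curvatures at the origin are
\[ H_+=-\Delta\psi_+(0)\qquad\text{and}\qquad H_-=\Delta\psi_-(0). \]
As $\psi_+\ge\psi_-$, we have $H_++H_-\le0$. By~\eqref{HH} and $h\ge0$, the function $h$ therefore tends to zero at the origin from both sides.

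Letting $x\to0$ from each side in~\eqref{TWO}, we find that $w(y)\ge|y_n|$ for all $y\in\R^n$. Since $w(0)=0$ and $|p|\le1$, it follows that $w(te_n)=|t|$ for all $t$, so $h(\pm e_n)=0$. Theorem~\ref{TH1} now gives $w=|x_n|$, contradicting the choice of $w$.
\end{proof}

\section{A comment about the exponent $\gamma=-2$}\label{S9}

The condition $\gamma>-2$ enters Theorem~\ref{TH1} through the inequality $1+s>0$. At $\gamma=-2$, that is $s=-1$, the resonant planar cones found in~\cite{DKV} are, in our variables,
\[ w(x)=x_2-cx_1+c|x|\qquad\text{in their positivity sector.} \]
For these cones,
\[ h=-\frac c{|x|}\qquad\text{and}\qquad D^2w+h\,\Id=h\,\frac{x\otimes x}{|x|^2}. \]
When $c<0$, they satisfy $|\nabla w|\le1$ and achieve equality in the lower bound of~\eqref{MAIN} at every point, in the angular direction. The resonance thus corresponds to the failure of the strict inequality in Theorem~\ref{TH1}.

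For $\gamma<-2$, that is $s\in(-2,-1)$, the bound itself breaks down. The one dimensional solutions of~\eqref{EQ} with $(w')^2=1-w^{-s}$ are positive in a slab, of class $C^2$ up to its boundary, and have unit slope there. Yet they satisfy $w''+h=(1+s)h<0$.

\begin{thebibliography}{CFFS25}

\bibitem[AC81]{AC} H. W. Alt and L. A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. \textbf{325} (1981), 105--144.

\bibitem[AP86]{AP} H. W. Alt and D. Phillips, \emph{A free boundary problem for semilinear elliptic equations}, J. Reine Angew. Math. \textbf{368} (1986), 63--107.

\bibitem[And12]{An} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. \textbf{16} (2012), 1413--1418.

\bibitem[Bel25]{Be} C. Bellettini, \emph{Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi}, Invent. Math. \textbf{240} (2025).

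\bibitem[CT25]{CT} M. Carducci and G. Tortone, \emph{Smoothness and stability in the Alt--Phillips problem}, arXiv:2507.10336.

\bibitem[CFFS25]{CFFS} H. Chan, X. Fern\'andez-Real, A. Figalli and J. Serra, \emph{Global stable solutions to the free boundary Allen--Cahn and Bernoulli problems in 3D are one-dimensional}, preprint (2025).

\bibitem[DJ09]{DJ} D. De Silva and D. Jerison, \emph{A singular energy minimizing free boundary}, J. Reine Angew. Math. \textbf{635} (2009), 1--21.

\bibitem[DS23]{DS} D. De Silva and O. Savin, \emph{The Alt--Phillips functional for negative powers}, Bull. Lond. Math. Soc. \textbf{55} (2023).

\bibitem[DKV22]{DKV} S. Dipierro, A. Karakhanyan and E. Valdinoci, \emph{Classification of global solutions of a free boundary problem in the plane}, arXiv:2203.11663.

\bibitem[Fer26]{FR} X. Fern\'andez-Real, \emph{Classification of blow-ups for the Alt--Phillips problem in three dimensions}, arXiv:2606.00538.

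\bibitem[FS26]{FS} X. Fern\'andez-Real and J. Serra, \emph{The stability conjecture for the Bernoulli problem in dimension four}, arXiv:2609.05669.

\bibitem[Ham93]{Ha} R. S. Hamilton, \emph{A matrix Harnack estimate for the heat equation}, Comm. Anal. Geom. \textbf{1} (1993), 113--126.

\bibitem[JS15]{JS} D. Jerison and O. Savin, \emph{Some remarks on stability of cones for the one-phase free boundary problem}, Geom. Funct. Anal. \textbf{25} (2015), 1240--1257.

\bibitem[KS24]{KS} A. Karakhanyan and T. Sanz-Perela, \emph{Stable cones in the Alt--Phillips free boundary problem}, arXiv:2403.13059.

\bibitem[LZ26]{LZ} Z. Long and J. Zhou, \emph{Global rigidity and the Hessian energy identity for the one-phase Bernoulli problem}, arXiv:2611.22799.

\bibitem[Mod85]{Mo} L. Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. \textbf{38} (1985), 679--684.

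\bibitem[Ope26]{OAI} OpenAI, \emph{The critical dimension for one-phase Bernoulli minimizers}, preprint (2026), github.com/openai/math.

\bibitem[SY25]{SY} O. Savin and H. Yu, \emph{Stable and minimizing cones in the Alt--Phillips problem}, arXiv:2502.18192.

\bibitem[SS81]{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. \textbf{34} (1981), 741--797.

\bibitem[SZ98]{SZ} P. Sternberg and K. Zumbrun, \emph{Connectivity of phase boundaries in strictly convex domains}, Arch. Rational Mech. Anal. \textbf{141} (1998), 375--400.

\bibitem[Wei98]{We} G. S. Weiss, \emph{Partial regularity for weak solutions of an elliptic free boundary problem}, Comm. Partial Differential Equations \textbf{23} (1998), 439--455.

\end{thebibliography}

\end{document}
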